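\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\RG}{\mathrm{R}\Gamma}

\title{Spaces of initial values of higher-dimensional Painlev\'e-type equations:
Hodge cohomology and uniqueness of the equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

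\begin{document}
\maketitle

\begin{abstract}
The space of initial values of a Painlev\'e-type equation associated with Fuchsian systems
is a non-compact moduli space $M$ of logarithmic connections.
We determine the dimensions of all the algebraic cohomology groups $H^q(M,\Omega^p)$,
in every rank and genus and for all values of the exponents.
They are finite and equal to the perverse Betti numbers of the autonomous limit,
and the Hodge--de Rham spectral sequence of $M$ degenerates.
On the Riemann sphere it follows, in every dimension, that the space of initial values determines the equation
and that its first order deformations are classified by periods.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The Painlev\'e equations can be studied in two ways.
They are the isomonodromic deformation equations of certain linear differential equations.
They are also attached to certain open algebraic surfaces, the \textit{spaces of initial values} of Okamoto~\cite{O}.

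The second point of view does not refer to a linear equation, and it loses no information.
Takano and his collaborators~\cite{ShT,MMT} showed that a Painlev\'e system is the only algebraic Hamiltonian system
which is regular on its whole space of initial values.
Sakai~\cite{Sak1} classified the surfaces and identified the parameters of the equations with periods of the symplectic form.
Saito, Takebe, and Terajima~\cite{STT} derived the equations from the deformation theory of the surfaces.

In higher dimensions the first point of view has been the main one.
Isomonodromic deformation equations are called \textit{Painlev\'e-type equations}.
Those with four-dimensional phase space were arranged into a degeneration scheme in~\cite{KNS,K1,K3}.
The scheme starts from the four Fuchsian spectral types
\begin{equation}\label{eq:four}
11,11,11,11,11,\qquad 21,21,111,111,\qquad 31,22,22,1111,\qquad 22,22,22,211,
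\end{equation}
which give the Garnier, Fuji--Suzuki, Sasano, and sixth matrix Painlev\'e systems.
Spaces of initial values exist in all dimensions, as moduli spaces of parabolic connections~\cite{IIS,In}.
Do these spaces determine the equations, and are their deformations governed by periods?

These are questions about $H^0$ and $H^1$ of the tangent sheaf of a non-compact variety.
For surfaces they are answered by means of an explicit compactification.
The purpose of this paper is to answer them in every dimension, by computing the cohomology of all the sheaves $\Omega^p$.
Throughout the paper, coherent sheaves and their cohomology are algebraic.

Let $M$ be the moduli space of stable parabolic logarithmic connections on a compact Riemann surface $X$,
with given spectral type, degree, and exponents.
We make the usual assumption which ensures that $M$ is smooth:
the degree and the parts of the spectral type have no common divisor, and the parabolic weights are generic.
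The first condition always holds for the types (\ref{eq:four}). The exponents are arbitrary.
Let $M_0$ be the corresponding moduli space of Higgs bundles, that is, the phase space of the autonomous limit.
Its Hitchin map defines the perverse filtration $P$ on $H^*(M_0,\C)$.
The definitions are recalled in Section~\ref{sec:spaces}.

\begin{thm}\label{thm:main}
For all $p$ and $q$,
\begin{equation}\label{eq:main}
\dim H^q(M,\Omega^p)=\dim \Gr^P_p H^{p+q}(M_0,\C).
\end{equation}
In particular these groups are finite-dimensional.
The spectral sequence $H^q(M,\Omega^p)\Rightarrow H^{p+q}(M,\C)$ degenerates at $E_1$.
\end{thm}

Thus the Hodge cohomology of $M$ behaves like that of a projective variety.
This is a property of the algebraic structure alone.
For generic exponents the complex manifold underlying $M$ is a character variety, hence is Stein.

\begin{cor}\label{cor:main}
Let $X=\mathbb{P}^1$.
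\begin{enumerate}
\item Every regular function on $M$ is locally constant, $H^q(M,\cO)=0$ for $q>0$, and $H^0(M,T_M)=0$.
\item The derivative of the class of the symplectic form gives an isomorphism
\[
H^1(M,T_M)\simeq H^2(M,\C)/H^0(M,\Omega^2).
\]
\item Let the positions $t_i$ of the singular points vary.
A holomorphic vector field on the family of the spaces $M$, which lifts $\partial/\partial t_i$
and is algebraic along each fiber, is the vector field of the Painlev\'e-type equation.
\end{enumerate}
\end{cor}

Here we review the earlier results.
For the sixth Painlev\'e equation, $H^*(M,\cO)$ was computed by Arinkin and Lysenko~\cite{AL};
Matsubara~\cite{Ma} treated rank two with five singular points.
The absence of non-constant functions on moduli spaces of logarithmic connections in higher genus goes back to~\cite{BRag}.
For closed curves, Frenkel and Teleman~\cite{FT} computed the cohomology of the structure sheaf of the stack of local systems
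by relating it to the de Rham complex of the Hitchin base. This is the model for our case $p=0$.
Uniqueness statements like (3) are known for particular systems, among polynomial Hamiltonians of bounded degree (see for example~\cite{Ss}).
To our knowledge, even the finite-dimensionality in Theorem~\ref{thm:main} was not known for general $p$, beyond rank one and dimension two.

Formula (\ref{eq:main}) has the same shape as the identity between Hodge and perverse numbers of
\textit{compact} hyperk\"ahler manifolds, due to Shen and Yin~\cite{SY1}.
Our proof rests on Saito's theory of Hodge modules~\cite{Sai} and on a symmetry of Lagrangian fibrations
conjectured in~\cite{SY2} and proved by Schnell~\cite{Sch}.
The new observation is the following.
The deformation from $M_0$ to $M$ induces a differential on the infinite-dimensional Hodge cohomology of $M_0$,
and the symmetry turns the leading part of this differential into the exterior derivative.

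We treat regular singularities only.
The degenerate members of the scheme of~\cite{KNS,K1,K3} are not covered; see Remark~\ref{rem:irregular}.

This paper is organized as follows.
In Section~\ref{sec:spaces} we describe the degeneration of $M$ to $M_0$ and compute its Kodaira--Spencer class.
In Section~\ref{sec:autonomous} we study the Hodge cohomology of $M_0$.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Corollary~\ref{cor:main} in Section~\ref{sec:painleve}.

We show in advance the numbers $\dim H^q(M,\Omega^p)$ for the sixth Painlev\'e equation (left)
and the sixth matrix Painlev\'e system (right). All the other numbers are zero.
\begin{equation}\label{eq:tables}
\begin{array}{c|ccc}
q\backslash p&0&1&2\\ \hline
0&1&0&1\\
1&0&4&0
\end{array}
\qquad\qquad
\begin{array}{c|ccccc}
q\backslash p&0&1&2&3&4\\ \hline
0&1&0&1&0&1\\
1&0&5&0&5&0\\
2&0&0&14&0&0
\end{array}
\end{equation}

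\section{Spaces of initial values and their degeneration}\label{sec:spaces}

\subsection{Spectral types and parabolic $\lambda$-connections}

Let $X$ be a compact Riemann surface of genus $g$ with canonical bundle $K$.
Let $D=t_1+\cdots+t_k$ be a sum of $k\ge1$ distinct points.
A \textit{spectral type} of rank $r$ is a $k$-tuple $(m_{ij})$ of partitions $r=\sum_j m_{ij}$.
We fix a spectral type, an integer $e$, and complex \textit{exponents} $\theta_{ij}$ which satisfy the Fuchs relation
\begin{equation}\label{eq:Fuchs}
e+\sum_{i,j}m_{ij}\theta_{ij}=0.
\end{equation}

\begin{df}
Let $\lambda\in\C$. A \textit{parabolic $\lambda$-connection} consists of the following data:
\begin{itemize}
\item a vector bundle $E$ on $X$ of rank $r$ and degree $e$,
\item a flag in each fiber $E|_{t_i}$, whose graded pieces $E_{ij}$ have dimension $m_{ij}$,
\item a $\C$-linear map $\nabla\colon E\to E\otimes K(D)$ with $\nabla(hs)=\lambda s\otimes dh+h\nabla s$,
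whose residue at $t_i$ preserves the flag and acts on $E_{ij}$ as $\lambda\theta_{ij}$.
\qed
\end{itemize}
\end{df}

We assume that $e$ and the $m_{ij}$ have greatest common divisor one.
We fix generic parabolic weights, so that semistability implies stability.
Let $\lambda\colon\cM\to\C$ be the moduli space of stable parabolic $\lambda$-connections, and let $M_\lambda$ be its fibers.
The \textit{space of initial values} is $M=M_1$.
For $X=\mathbb{P}^1$ and $e=0$, the locus where $E$ is trivial is the usual phase space of Fuchsian systems with the given Riemann scheme.
We assume that $M$ is not empty and write $\dim M=2n$.
The case $n=0$ is trivial, so let $n>0$.

We say that a function or a form $\alpha$ on a variety with $\C^\times$-action has \textit{weight} $w$ if $s^*\alpha=s^w\alpha$ for $s\in\C^\times$.
A quasi-projective variety with $\C^\times$-action is \textit{semiprojective}
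if its fixed locus is projective and $\lim_{s\to0}s\cdot y$ exists for every point $y$.

The following facts are standard.
See \cite{Y1,Y2,BRam,LM} for Higgs bundles, \cite{IIS,In,Al} for $\lambda$-connections,
and \cite{Si} for the existence of limits.

\begin{thm}\label{thm:moduli}
\begin{enumerate}
\item $\cM$ is a quasi-projective fine moduli space, and $\lambda$ is smooth.
The tangent space of $M_\lambda$ is the first hypercohomology of
\[
C^\bullet=\bigl[\mathrm{PEnd}\,E\xrightarrow{\ \nabla\ }\mathrm{SPEnd}\,E\otimes K(D)\bigr].
\]
Here $\mathrm{PEnd}$ denotes the endomorphisms preserving the flags, and $\mathrm{SPEnd}$ those which moreover vanish on the $E_{ij}$.
The trace pairing $C^0\otimes C^1\to K$ defines a symplectic form $\sigma$ on $M_\lambda$.
\item The action $(\lambda,\nabla)\mapsto(s\lambda,s\nabla)$ makes $\cM$ semiprojective, and $\sigma$ has weight one on $M_0$.
\item The characteristic polynomial defines a projective morphism, the Hitchin map
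\[
f=(f_1,\ldots,f_N)\colon M_0\to\bigoplus_{l=1}^rH^0(X,K(D)^{\otimes l})=\C^N .
\]
The $f_j$ Poisson commute. A general non-empty fiber is a union of Lagrangian abelian varieties.
\item Let $\cE$ be the universal bundle on $M_0\times X$.
The ample line bundle on $M_0$ given by geometric invariant theory is a product of powers of $\det\RG(X,\cE)$ and of the $\det\cE_{ij}$,
on which the scalar automorphisms of $\cE$ act trivially.
\end{enumerate}
\end{thm}

By the decomposition theorem, $\mathrm{R}f_*\C[2n]\simeq\bigoplus_i\cP_i[n-i]$ with perverse sheaves $\cP_i$.
The \textit{perverse filtration} is normalized so that
\[
\Gr^P_iH^m(M_0,\C)=H^{m-n-i}(\C^N,\cP_i).
\]
The relative hard Lefschetz theorem gives
\begin{equation}\label{eq:RHL}
\Gr^P_iH^m(M_0,\C)\simeq\Gr^P_{2n-i}H^{m+2n-2i}(M_0,\C).
\end{equation}

\subsection{The Kodaira--Spencer class}

Let $\kappa\in H^1(M_0,T_{M_0})$ be the Kodaira--Spencer class of $\lambda\colon\cM\to\C$ at $0$.
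A class $v\in H^1(M_0,T_{M_0})$ and a function $h$ give a class $v(h)\in H^1(M_0,\cO)$.
It is the obstruction to extending $h$ to the first order deformation defined by $v$.
We write $\alpha\mapsto\alpha^\sharp$ for the isomorphism $\Omega^1\simeq T_{M_0}$ given by $\sigma$.
Chern classes are taken in Hodge cohomology.

It is convenient to consider more deformations.
Let $a$ and $b=(b_{ij})$ be complex numbers with $ae+\sum m_{ij}b_{ij}=0$, and let $\varepsilon^2=0$.
The parabolic $\varepsilon a$-connections whose residues act on $E_{ij}$ as $\varepsilon b_{ij}$
form a first order deformation of $M_0$.
Let $\kappa(a,b)$ be its class. Thus $\kappa=\kappa(1,\theta)$.

\begin{lem}\label{lem:KS}
Up to a non-zero factor independent of $(a,b)$,
\begin{equation}\label{eq:KS}
\kappa(a,b)=\Bigl(a\int_X\ch_2(\cE)+\sum_{i,j}b_{ij}\,c_1(\cE_{ij})\Bigr)^\sharp .
\end{equation}
\end{lem}

This is the first order form of the well-known description of spaces of connections as twisted cotangent bundles.

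\begin{proof}
Let $\Phi$ be the universal Higgs field.
Cover $M_0\times X$ by small affine open sets $U_\mu$ on which $\cE$ has a frame adapted to the flags.
Let $D_\mu=D^M_\mu+D^X_\mu$ be the trivial connection in this frame, split into its components along $M_0$ and $X$.
The Atiyah cocycle $D_\nu-D_\mu$ splits accordingly as $A^M+A^X$, and $A^M$ takes values in $\mathrm{PEnd}\,\cE$.
If $U_\mu$ meets $M_0\times\{t_i\}$, put $\vartheta_\mu=\bigoplus_j b_{ij}I_{m_{ij}}\,dz_i/z_i$,
where $z_i$ is a local parameter at $t_i$. Otherwise put $\vartheta_\mu=0$.

On $U_\mu$ the operator $\Phi+\varepsilon(aD^X_\mu+\vartheta_\mu)$ is an object of the deformed moduli problem.
The failure of these operators to agree on overlaps is the \v Cech cocycle
\[
\Gamma_{\mu\nu}=aA^X_{\mu\nu}+\vartheta_\nu-\vartheta_\mu
\]
with values in $C^1$.
Over an affine open subset of $M_0$, writing $\Gamma$ as a coboundary for $C^\bullet$ trivializes the deformation,
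and the differences of such trivializations form the Kodaira--Spencer cocycle.
Hence $\kappa(a,b)$ is, up to sign, the class of $\Gamma$ in $H^1(M_0,\mathrm{R}^1\mathrm{pr}_*C^\bullet)$,
where $\mathrm{pr}$ is the projection to $M_0$.

The identity of $T_{M_0}$, regarded as a section of $\mathrm{R}^1\mathrm{pr}_*C^\bullet\otimes\Omega^1$,
is represented by $(A^M_{\mu\nu},D^M_\mu\Phi)$.
Since $\sigma$ pairs $C^0$ with $C^1$, the contraction of $\kappa(a,b)$ with $\sigma$ is $\pm\int_X\tr(A^M\cup\Gamma)$.

The cocycle $\tr(A^M\cup A^X)$ represents the mixed component of $\ch_2(\cE)$. This gives the first term of (\ref{eq:KS}).
The remaining part of $\tr(A^M\cup\Gamma)$ is, up to sign, the coboundary of the cochain $\tr(A^M\cup\vartheta)$.
This cochain has simple poles along $M_0\times D$, with residues $\sum_jb_{ij}\tr(A^M|\cE_{ij})$.
The integral over $X$ of its coboundary is the sum of these residues, which gives the second term.
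The relative sign of the two terms is the sign in (\ref{eq:Fuchs}), which comes from the same residue sequence.
It is also the sign for which (\ref{eq:KS}) is unchanged when $\cE$ is twisted by a line bundle on $M_0$.
\end{proof}

\begin{prop}\label{prop:KS}
There are an ample line bundle on $M_0$, with class $\omega\in H^1(M_0,\Omega^1)$, and a constant $c\ne0$ such that
\begin{equation}\label{eq:condition}
\kappa(f_j)=c\,\omega^\sharp(f_j)\quad\text{in } H^1(M_0,\cO)\qquad(j=1,\ldots,N).
\end{equation}
\end{prop}

\begin{proof}
By the Grothendieck--Riemann--Roch theorem, the class of $\det\RG(X,\cE)$ is
$\int_X\ch_2(\cE)+(1-g)\sum_jc_1(\cE_{1j})$.
So Theorem~\ref{thm:moduli}(4) and Lemma~\ref{lem:KS} give an ample class $\omega$ and an admissible pair $(a,b)$ with
\[
\omega^\sharp=\kappa(a,b)=a\kappa+\kappa(0,b-a\theta).
\]
The deformation with class $\kappa(0,b-a\theta)$ still parametrizes Higgs fields.
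The coefficients of the characteristic polynomial extend to it, so this class annihilates every $f_j$.
Hence $\omega^\sharp(f_j)=a\kappa(f_j)$.

It remains to see that $a\neq0$.
The class $\omega^\sharp(f_j)$ is, up to sign, the contraction of $\omega$ with the Hamiltonian vector field of $f_j$.
These fields span the tangent bundle of a component $A$ of a general fiber.
Since $\omega$ polarizes $A$, contraction with $\omega$ is injective on $H^0(A,T_A)$.
Thus $\omega^\sharp(f_j)\ne0$ for some $j$.
\end{proof}

\begin{rem}\label{rem:general}
From now on connections play no role in the proof of Theorem~\ref{thm:main}.
The theorem holds for the fiber $M_1$ of any smooth function $\lambda$ of weight one on a semiprojective variety,
under the following conditions on $M_0$.
It has pure dimension $2n$, a symplectic form of weight one,
and a projective morphism $f$ to $\C^N$ whose components Poisson commute and satisfy (\ref{eq:condition}).
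\qed
\end{rem}

\section{Hodge cohomology of the autonomous limit}\label{sec:autonomous}

Put
\[
H=\bigoplus_{p,q}H^q(M_0,\Omega^p).
\]
This space is infinite-dimensional. We call $p$ the \textit{form degree} and $m=p+q$ the \textit{total degree}.
The following operators act on $H$:
\begin{itemize}
\item the exterior derivative $d$,
\item multiplication by $\sigma$ and by $\omega$, both of which commute with $d$,
\item contraction $\Lambda$ with the Poisson bivector, normalized by $[\sigma,\Lambda]=p-n$,
\item contraction $\iota_v$ with a class $v\in H^1(M_0,T_{M_0})$.
\end{itemize}
We have $[\omega,\Lambda]=\pm\iota_{\omega^\sharp}$.

Let $\delta\colon H^q(M_0,\Omega^p)\to H^{q+1}(M_0,\Omega^p)$ be the connecting homomorphism of
\[
0\to\Omega^p_{M_0}\xrightarrow{\ \lambda\ }\Omega^p_{\cM/\C}/\lambda^2\to\Omega^p_{M_0}\to0 .
\]
It is a Bockstein operator, so $\delta^2=0$.
Two local trivializations of the first order deformation differ by a vector field, which acts on forms by its Lie derivative.
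By Cartan's formula,
\begin{equation}\label{eq:delta}
\delta=\pm[d,\iota_\kappa].
\end{equation}
The aim of this section is to bound the cohomology of $\delta$.

\subsection{Weights}

We write $b(Y)$ for the sum of the Betti numbers of $Y$.
The next lemma is a standard argument with local cohomology, as in~\cite{Te}.

\begin{lem}\label{lem:weights}
Let $Y$ be smooth and semiprojective.
\begin{enumerate}
\item For an equivariant vector bundle $\mathcal{V}$, the weights of $H^*(Y,\mathcal{V})$ are bounded below.
\item The weight zero part of $\bigoplus_{p,q} H^q(Y,\Omega^p)$ has dimension at most $b(Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a component $F$ of the fixed locus, let $S_F$ be the set of points whose limit lies in $F$, and let $c_F$ be its codimension.
By the theorem of Bia{\l}ynicki-Birula, $S_F$ is an affine bundle over $F$,
the $S_F$ can be ordered so that their successive unions are closed, and
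\begin{equation}\label{eq:BB}
b_m(Y)=\sum_Fb_{m-2c_F}(F)
\end{equation}
(see~\cite{HRV}). It suffices to bound the local cohomology along each $S_F$.

Write $T_Y|_F=T_F\oplus T^+\oplus T^-$, where $T^+$ is tangent to the fibers of $S_F$.
Filter by the order of the pole along $S_F$, and then by the degree along the fibers.
This bounds each weight space of the local cohomology by the same weight space of
\[
H^{*-c_F}\bigl(F,\ \mathcal{V}|_F\otimes\det T^-\otimes\mathrm{Sym}\,T^-\otimes\mathrm{Sym}\,(T^+)^*\bigr).
\]
Sections of $T^-$ and of $(T^+)^*$ have positive weight. This proves (1).

The weights of $\bigwedge^l(T^-)^*\otimes\det T^-$ are positive for $l<c_F$ and zero for $l=c_F$.
So for $\mathcal{V}=\bigoplus_p\Omega^p$ the weight zero part of the displayed group is the Hodge cohomology of the projective manifold $F$.
It has dimension $b(F)$, and (2) follows from (\ref{eq:BB}).
\end{proof}

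\subsection{The perverse filtration on $H$}

Let $W=\C\langle x_1,\ldots,x_N,\partial_1,\ldots,\partial_N\rangle$ be the Weyl algebra with its order filtration,
and let $R=\mathrm{gr}\,W=\C[x,\xi]$. Let $x_j$ act on forms by $f_j$. Consider the complex of right $W$-modules
\[
\cD=\RG\bigl(M_0,\ \Omega^\bullet\otimes_{\C[x]}W\bigr),\qquad
\alpha\otimes Q\mapsto d\alpha\otimes Q+\sum_jdf_j\wedge\alpha\otimes\partial_jQ,
\]
with the filtration $F_l=\bigoplus_p\Omega^p\otimes F_{l+p}W$.
Up to a shift, it is the filtered direct image of the constant Hodge module.
We use the following theorem.

\begin{thm}[{Saito \cite[Th\'eor\`eme 5.3.1]{Sai}}]\label{thm:Saito}
The filtered complex $\cD$ is strict, and $H^{n+i}(\cD)$ corresponds to the perverse sheaf $\cP_i$.
For $l\ge0$, the map $\omega^l\colon H^{2n-l}(\cD)\to H^{2n+l}(\cD)$ is an isomorphism of filtered modules, up to a shift of the filtration.
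Consequently $\cD$ is isomorphic, in the filtered derived category, to the direct sum of its shifted cohomology modules.
\end{thm}

The associated graded complex is
\[
\cK=\RG(M_0,\cA),\qquad \cA=\bigl(\Omega^\bullet[\xi_1,\ldots,\xi_N],\ \Delta\bigr),\qquad
\Delta=\sum_j\xi_j\,df_j\wedge{}.
\]
By strictness, $H^m(\cK)=\mathrm{gr}\,H^m(\cD)$.
For a complex $\mathcal{L}$ of $R$-modules we put $\overline{\mathcal{L}}=\mathcal{L}\otimes^{\mathbf L}_RR/(\xi)$.
The cohomology of $\overline{\cK}$ is $H$.

\begin{df}
Let $P_iH\subset H$ be the image of the cohomology of $\overline{\tau_{\le n+i}\cK}$.
Put $G_i=P_iH/P_{i-1}H$ and $G=\bigoplus_iG_i$.
An operator on $H$ has \textit{shift} $l$ if it maps $P_iH$ into $P_{i+l}H$ for every $i$.
\qed
\end{df}

The filtration $P$ is finite and is compatible with the gradings by $p$ and $m$.
A morphism $\cK\to\cK[l]$ in the derived category of $R$-modules induces an operator of shift $l$.
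Since $\cK$ splits, $G_i$ is the cohomology of $\overline{H^{n+i}(\cK)}[-n-i]$.
Hence Theorem~\ref{thm:Saito} gives
\begin{equation}\label{eq:HL}
\omega^l\colon G_{n-l}\xrightarrow{\ \sim\ }G_{n+l}\qquad(l\ge0).
\end{equation}

\begin{lem}\label{lem:d}
The operator $d$ has shift $0$.
The cohomology of $(G_i,d)$ in total degree $m$ has the same dimension as $\Gr^P_iH^m(M_0,\C)$.
\end{lem}

\begin{proof}
The complex $\cD\otimes^{\mathbf L}_W\C[x]$ is the algebraic de Rham complex of $M_0$, filtered by the form degree.
The first page of its spectral sequence is $(H,d)$.
By Theorem~\ref{thm:Saito}, this spectral sequence is a direct sum indexed by $i$, and the decomposition splits $P$.
The $i$-th summand starts from $(G_i,d)$ and converges to $\Gr^P_iH^*(M_0,\C)$.

Let $Z$ be the vector field which generates the $\C^\times$-action.
Then $d\iota_Z+\iota_Zd$ acts on $H$ as multiplication by the weight.
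So the cohomology of $(H,d)$ has weight zero.
By Lemma~\ref{lem:weights}(2), its dimension is at most $b(M_0)$.
Therefore the spectral sequence, and each of its summands, degenerates at the second page.
\end{proof}

\begin{lem}\label{lem:shifts}
\begin{enumerate}
\item Multiplication by a class in $H^q(M_0,\Omega^p)$ has shift $p+q$.
\item Multiplication by $\sigma$ has shift $1$.
\item $\Lambda$ has shift $-1$.
\item If $v\in H^1(M_0,T_{M_0})$ and $v(f_j)=0$ for all $j$, then $\iota_v$ has shift $0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The wedge product is a morphism of complexes $\Omega^p[-p]\otimes_{\cO}\cA\to\cA$.
So the class defines a morphism $\cK\to\cK[p+q]$.

(2) We have $\sigma=d\beta$ with $\beta=\iota_Z\sigma$.
Multiplication by $\beta$ is a homotopy from the endomorphism $\sigma$ of $\cD$ to zero.
Thus $\sigma$ acts as zero on $H^*(\cD)$, and by strictness also on $H^*(\cK)$.
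Now consider the composite
\[
\tau_{\le m}\cK\xrightarrow{\ \sigma\ }\cK[2]\to(\tau_{\ge m+2}\cK)[2].
\]
Its source lies in degrees $\le m$ and its target in degrees $\ge m$.
So it is determined by the map $H^m(\cK)\to H^{m+2}(\cK)$, and it vanishes.
Hence $\sigma$ restricted to $\tau_{\le m}\cK$ factors through $(\tau_{\le m+1}\cK)[2]$.

(3) Put $\iota_j=[\Lambda,df_j\wedge{}]$.
Up to sign, this is contraction with the Hamiltonian vector field of $f_j$.
Since the $f_j$ Poisson commute, we have on $\cA$
\begin{equation}\label{eq:commute}
\Lambda\Delta-\Delta\Lambda=\sum_j\xi_j\iota_j,\qquad \iota_j\Delta+\Delta\iota_j=0.
\end{equation}
For a complex $\mathcal{L}$ of $R$-modules, let $C(\mathcal{L})$ be the cone of
$(\xi_1,\ldots,\xi_N)\colon\mathcal{L}^{\oplus N}\to\mathcal{L}$.
The relations (\ref{eq:commute}) say that $\alpha\mapsto(\Lambda\alpha,(\iota_j\alpha)_j)$
is a morphism of complexes $\cA\to C(\cA)[-2]$.
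We obtain a morphism $\Psi\colon\cK\to C(\cK)[-2]$.

The complex $C(\tau_{\ge m}\cK)[-2]$ lies in degrees $\ge m+1$,
so it receives no non-zero morphism from $\tau_{\le m}\cK$.
Therefore $\Psi$ restricted to $\tau_{\le m}\cK$ factors through $C(\tau_{\le m-1}\cK)[-2]$.
Modulo $\xi$ the cone splits, functorially in $\mathcal{L}$:
\[
\overline{C(\mathcal{L})}=\overline{\mathcal{L}}\oplus\overline{\mathcal{L}}^{\oplus N}[1].
\]
The first component of $\overline{\Psi}$ is $\Lambda$. Hence $\Lambda P_iH\subset P_{i-1}H$.

(4) Let $\mathcal{T}$ be the complex $df\colon T_{M_0}\to\cO^{\oplus N}$, in degrees $0$ and $1$.
For a local vector field $u$ we have $\iota_u\Delta+\Delta\iota_u=\sum_ju(f_j)\xi_j$. So
\[
u\otimes\alpha\mapsto\iota_u\alpha,\qquad (h_j)_j\otimes\alpha\mapsto-\sum_jh_j\xi_j\alpha
\]
defines a morphism of complexes $\mathcal{T}\otimes_{\cO}\cA\to\cA[-1]$.
By assumption, $v$ lifts to the first hypercohomology of $\mathcal{T}$.
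A lift defines a morphism $\cK\to\cK$, whose reduction modulo $\xi$ is $\iota_v$.
\end{proof}

\begin{rem}
For Lagrangian fibrations, the compatibility of $\sigma$ and $\Lambda$ with the perverse filtration,
and the resulting symmetry of $G$ used below, are due to Schnell~\cite{Sch}.
We have included proofs because our $f$ is not surjective,
and because we need $d$ and $\iota_v$ in the same framework.
\qed
\end{rem}

\subsection{Two reflections}

We recall an elementary fact.
Let $(u_+,u_0,u_-)$ be an $\mathfrak{sl}_2$-triple of operators on a vector space,
such that $u_0$ is diagonalizable with finitely many eigenvalues.
Put $w=e^{u_+}e^{-u_-}e^{u_+}$. For an operator $S$,
\begin{align}
[u_0,S]=S,\quad [u_+,S]=0\quad&\Longrightarrow\quad wSw^{-1}=\pm[u_-,S],\label{eq:w1}\\
[u_0,S]=-S,\quad [u_+,[u_+,S]]=0\quad&\Longrightarrow\quad wSw^{-1}=\pm[u_+,S].\label{eq:w2}
\end{align}
Indeed, the adjoint action is locally finite,
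and in both cases a non-zero $S$ generates a two-dimensional representation.

\begin{prop}\label{prop:delta}
The cohomology of $\delta$ at $H^q(M_0,\Omega^p)$ has dimension at most $\dim\Gr^P_pH^{p+q}(M_0,\C)$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:d} and~\ref{lem:shifts}, the operators $d,\sigma,\Lambda,\omega$ induce operators on $G$.
We denote them by the same letters. Their degrees with respect to $(p,i,m)$ are
\[
d:(1,0,1),\qquad\sigma:(2,1,2),\qquad\Lambda:(-2,-1,-2),\qquad\omega:(1,2,2).
\]
On $G$ put $\partial=[\Lambda,d]$, the Koszul--Brylinski differential~\cite{Br}, and put
\[
\delta_1=[\omega,\partial]=[[\omega,\Lambda],d].
\]

\textit{The leading part of $\delta$.}
By Proposition~\ref{prop:KS}, $\kappa=c\,\omega^\sharp+v$ with $v(f_j)=0$ for all $j$.
By (\ref{eq:delta}), we have on $H$
\[
\delta=\pm c\,[[\omega,\Lambda],d]\pm[d,\iota_v].
\]
The first term has shift $1$. The second has shift $0$ by Lemma~\ref{lem:shifts}(4).
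So $\delta$ has shift $1$ and induces $\pm c\,\delta_1$ on $G$.
Since $P$ is finite and $c\neq 0$, the cohomology of $(H,\delta)$ is bounded by that of $(G,\delta_1)$ for each pair $(p,m)$.

\textit{The first reflection.}
The operators $(\sigma,p-n,\Lambda)$ form an $\mathfrak{sl}_2$-triple on $G$. Let $w_\sigma$ be its reflection.
The operator $d$ raises $p$ by one and commutes with $\sigma$. By (\ref{eq:w1}),
\[
w_\sigma d\,w_\sigma^{-1}=\pm\partial.
\]
The effect of $w_\sigma$ on the degrees is
\[
(p,i,m)\mapsto(2n-p,\ i+n-p,\ m+2n-2p).
\]

\textit{The second reflection.}
By (\ref{eq:HL}), $\omega$ and $i-n$ belong to an $\mathfrak{sl}_2$-triple on $G$. Let $w_\omega$ be its reflection.
Its effect on the degrees is
\[
(p,i,m)\mapsto(p+n-i,\ 2n-i,\ m+2n-2i).
\]
On $H$, the operator $[\omega,[\omega,\Lambda]]$ is multiplication by the class $\pm\iota_{\omega^\sharp}\omega\in H^2(M_0,\cO)$.
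By Lemma~\ref{lem:shifts}(1) it has shift $2$.
The corresponding commutator on $G$ raises $i$ by $3$, so it is zero.
Since $\omega$ commutes with $d$, we get $[\omega,[\omega,\partial]]=0$ on $G$.
The operator $\partial$ lowers $i$ by one. By (\ref{eq:w2}),
\[
w_\omega\partial\,w_\omega^{-1}=\pm\delta_1.
\]

\textit{Conclusion.}
The map $w_\omega w_\sigma$ is an isomorphism from $(G,d)$ to $(G,\pm\delta_1)$. Its effect on the degrees is
\[
(p,i,m)\mapsto(2n-i,\ n+p-i,\ m+2n-2i).
\]
By Lemma~\ref{lem:d}, the cohomology of $\delta_1$ in form degree $2n-i$ and total degree $m+2n-2i$
has dimension $\dim\Gr^P_iH^m(M_0,\C)$.
By (\ref{eq:RHL}) this equals $\dim\Gr^P_{2n-i}H^{m+2n-2i}(M_0,\C)$.
\end{proof}

\section{Hodge cohomology of the spaces of initial values}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $p$ and put $V^q=H^q(\cM,\Omega^p_{\cM/\C})$.
This is a graded $\C[\lambda]$-module, and its weights are bounded below by Lemma~\ref{lem:weights}(1).
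Hence its quotient $V^q/V^q_{\mathrm{tors}}$ by the torsion submodule is free.
Multiplication by $\lambda-1$ is injective on a graded module, and bijective on a graded torsion module.
The long exact sequence for $\lambda-1$ therefore gives $H^q(M,\Omega^p)=V^q/(\lambda-1)V^q$, and
\begin{equation}\label{eq:rank}
\dim H^q(M,\Omega^p)=\operatorname{rank}V^q=\dim V^q/(\lambda V^q+V^q_{\mathrm{tors}}).
\end{equation}

Next consider the long exact sequence for $\lambda$:
\[
V^q\xrightarrow{\ \lambda\ }V^q\xrightarrow{\ \rho\ }H^q(M_0,\Omega^p)\xrightarrow{\ \gamma\ }V^{q+1}\xrightarrow{\ \lambda\ }V^{q+1}.
\]
We have $\delta=\rho\gamma$.
So $\rho(V^q)$ lies in the kernel of $\delta$, and the image of $\delta$ is $\rho(\ker\lambda)$.
Hence $V^q/(\lambda V^q+\ker\lambda)$ embeds into the cohomology of $\delta$.
Since $\ker\lambda\subset V^q_{\mathrm{tors}}$, formula (\ref{eq:rank}) and Proposition~\ref{prop:delta} give
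\begin{equation}\label{eq:upper}
\dim H^q(M,\Omega^p)\le\dim\Gr^P_pH^{p+q}(M_0,\C).
\end{equation}

All the fibers of a smooth function of positive weight on a smooth semiprojective variety
have the same Betti numbers~\cite[Corollary 1.3.3]{HRV}.
Together with Grothendieck's algebraic de Rham theorem and (\ref{eq:upper}), this gives
\[
b_m(M)\le\sum_{p+q=m}\dim H^q(M,\Omega^p)\le b_m(M_0)=b_m(M).
\]
So both inequalities are equalities.
The first equality is the degeneration at $E_1$. The second forces equality in (\ref{eq:upper}).
\end{proof}

\begin{cor}\label{cor:vanishing}
In any genus, $H^q(M,\Omega^p)=0$ unless $q\le\min(p,2n-p)$. Moreover
\[
H^0(M,T_M)\simeq H^1(M,\C),\qquad H^1(M,T_M)\simeq H^2(M,\C)/H^0(M,\Omega^2).
\]
\end{cor}

\begin{proof}
At a fixed point of $M_0$, the form $\sigma$ pairs coordinates of weight $w$ with coordinates of weight $1-w$.
So exactly $n$ of the weights are non-positive, that is, $\dim F+c_F=n$.
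By (\ref{eq:BB}), $b_m(M_0)=0$ for $m>2n$.
Thus $H^q(M,\Omega^p)=0$ for $q>2n-p$.
The symplectic form of $M$ gives $\Omega^p\simeq\Omega^{2n-p}$, so the group also vanishes for $q>p$.

In particular $H^1(M,\cO)=H^2(M,\cO)=0$.
The two isomorphisms now follow from $T_M\simeq\Omega^1$ and the degeneration at $E_1$.
\end{proof}

\begin{rem}
Let $g\ge2$ and $k=1$, and let the flag be trivial.
Then $M$ is analytically isomorphic to the twisted character variety $M_{\mathrm{B}}$ of the closed surface.
Combining Theorem~\ref{thm:main} with the $P=W$ theorem~\cite{MS,HMMS}, we obtain
\[
\dim H^q(M,\Omega^p)=\dim\Gr^W_{2p}H^{p+q}(M_{\mathrm{B}},\C),
\]
where $W$ now denotes the weight filtration.
\qed
\end{rem}

\section{Painlev\'e-type equations}\label{sec:painleve}

In this section $X=\mathbb{P}^1$.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The Betti numbers of $M$ are those of $M_0$, so they do not depend on the exponents.
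For generic exponents, $M$ is analytically isomorphic to a character variety with generic semisimple conjugacy classes.
Its Poincar\'e polynomial is given by Mellit's formula~\cite{Me}, which in genus zero contains only even powers.
Thus $b_1(M)=b_3(M)=0$.

(1) This follows from $b_1(M)=0$, Corollary~\ref{cor:vanishing}, and the degeneration at $E_1$.

(2) Since $b_3(M)=0$, Theorem~\ref{thm:main} gives $H^1(M,\Omega^2)=H^0(M,\Omega^3)=0$.
Consider a first order deformation of the variety $M$, with class $v$.
By the first vanishing, $\sigma$ extends to a relative $2$-form, uniquely up to $\varepsilon H^0(M,\Omega^2)$.
By the second, the extension is closed.
By Griffiths transversality, the Gauss--Manin derivative of its class maps to $\pm\iota_v\sigma$ in
$H^1(M,\Omega^1)=H^2(M,\C)/H^0(M,\Omega^2)$.
The map $v\mapsto\iota_v\sigma$ is bijective.

(3) The vector field of the Painlev\'e-type equation is regular and algebraic on the whole family (cf.~\cite{IIS,In}).
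Indeed, to move $t_i$ to first order, one translates a formal disc around $t_i$ together with the parabolic connection on it,
and glues it back by the infinitesimal parallel transport of $\nabla$.
This construction is algebraic and applies at every point of $M$.
Any other lift of $\partial/\partial t_i$ as in the statement differs from this one, on each fiber, by an element of $H^0(M,T_M)$.
This group is zero by (1).
\end{proof}

In (3) the vector field is not assumed to be Hamiltonian, and no bound on its degree is imposed.
The statement applies to the four spectral types (\ref{eq:four}), to the Garnier systems in any number of variables,
and to the sixth matrix Painlev\'e systems of any size.

\begin{eg}
For the spectral type $11,11,11,11$ of the sixth Painlev\'e equation,
$M_0$ is an elliptic surface $S$ over $\C$ with one singular fiber, of type $I_0^*$.
The non-zero spaces $\Gr^P_iH^m(S,\C)$ have dimensions $1,4,1$ for $(i,m)=(0,0),(1,2),(2,2)$.
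This gives the first table in (\ref{eq:tables}).

Now consider the spectral type $22,22,22,211$ of the sixth matrix Painlev\'e system.
For a suitable degree and suitable weights, $M_0$ is the Hilbert scheme of two points on $S$~\cite{Gr}.
For generic exponents, $M$ does not depend on the weights, and Schlesinger transformations change the degree arbitrarily.
So by Theorem~\ref{thm:main} this choice does not affect the numbers. We have
\[
H^*(M_0,\C)=\mathrm{Sym}^2H^*(S,\C)\oplus H^{*-2}(S,\C).
\]
The perverse degree is additive on the first summand and is raised by one on the second~\cite{Z}.
This gives the second table in (\ref{eq:tables}).
In particular $\dim H^1(M,T_M)=5$, which is the number of parameters $\alpha,\beta,\gamma,\delta,\zeta$
of the Hamiltonian $H^{\mathrm{Mat}}_{\mathrm{VI}}$ in~\cite{K1}.
\qed
\end{eg}

\begin{rem}\label{rem:irregular}
For linear systems with irregular singular points, the action $\nabla\mapsto s\nabla$ rescales the leading coefficients of the HTL canonical forms,
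and it does not in general give a smooth family as in Remark~\ref{rem:general}.
We used such a family in Lemma~\ref{lem:d} and in Section~\ref{sec:proof}.
We expect (\ref{eq:main}) to hold also for irregular systems, including those of ramified type, but we have not proved it.
\qed
\end{rem}

\end{document}
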